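\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{Non-K\"ahler compact Ricci solitons from a high-dimensional limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact shrinking Ricci soliton need not be built from Einstein and K\"ahler pieces.
For every sufficiently large $n$, the quaternionic projective space $\HP^n$ carries a shrinking gradient Ricci soliton that is not Einstein.
This manifold is not a product and has no K\"ahler metric.
The same argument produces inhomogeneous Einstein metrics on $\HP^n$, whose number grows at least linearly in $n$.
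As the dimension tends to infinity, the elliptic equations become the Ricci flow, with a squared radius in the role of time.
Each metric is obtained by joining two ancient solutions of this flow, and the first correction to the limit decides which pairs can be joined.
\end{abstract}

\maketitle

\section{Introduction}

An elliptic equation in very many variables can behave like a parabolic equation in a few.
If a function depends on a large group of variables only through their squared radius, then the first derivative in that quantity appears in the Laplacian with a coefficient comparable to the dimension.
The second derivative is negligible by comparison, and the squared radius becomes a time variable.
Here we use this mechanism to construct solutions of
\begin{equation}\label{sol}
\Ric(g)+\nabla^2 f=g
\end{equation}
on closed manifolds.
Such a pair $(g,f)$ is a shrinking gradient Ricci soliton. When $f$ is constant, $g$ is an Einstein metric.

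The point of view goes back to Perelman \cite[Section 6]{P}.
Davey \cite{D} made it into a general method, and deduced Carleman estimates and monotonicity formulas for parabolic equations from elliptic results that hold in every dimension.
We use the same change of variables but pass information the other way, from the parabolic limit to a large finite dimension.
That direction was used by de Dios Pont \cite{dDP} for the hot spots problem.
The Ricci flow has also appeared in formal large-dimension expansions of the Einstein equations, in work of Emparan and Suzuki \cite{ES}.

Our main application concerns a long-standing question about compact solitons.
The first non-Einstein examples were found by Koiso \cite{K} and Cao \cite{C1}, and many more were constructed by Wang and Zhu \cite{WZ} and by Dancer and Wang \cite{DW}, among others.
These are all K\"ahler.
The question is whether every compact soliton is obtained from Einstein metrics and K\"ahler solitons by taking products and quotients; see \cite{C2} and \cite{DHW}.
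Dancer, Hall and Wang \cite{DHW} studied it analytically and numerically among metrics of cohomogeneity one without finding a counterexample, and we know of none in later work.
The non-K\"ahler shrinking solitons of Angenent and Knopf \cite{AK} are not compact.
Theorem \ref{ThmS} answers the question in the negative: for all large $n$, there is a non-Einstein solution of \eqref{sol} on $\HP^n$.

The second application concerns Einstein metrics on the same manifolds.
Ziller \cite{Z} showed that the symmetric metric is the only homogeneous one.
B\"ohm \cite{Bo} found an inhomogeneous Einstein metric on $\HP^2$, and Chi \cite{Ch} constructed Einstein metrics on $\HP^n\#\overline{\HP}{}^n$ for all $n\ge2$.
We know of no earlier non-symmetric Einstein metric on $\HP^n$ with $n$ large.
Theorem \ref{ThmE} gives at least $c_0n$ of them, where $c_0>0$ is absolute.
In neither theorem do we compute how large $n$ has to be, and the method says nothing about low dimensions.

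Section \ref{GD} reduces \eqref{sol} to ordinary differential equations and solves them near the singular orbits.
Section \ref{PR} introduces the time variable, identifies the parabolic limit, and describes the plan of the proof.
Convergence to the limit is proved in Section \ref{SO}, away from a turning point that is studied in Section \ref{TP}.
The two halves of the metric are joined in Section \ref{MA}.
Sections \ref{RS} and \ref{EM} contain the two theorems.

\section{Geometric Details}\label{GD}

This section sets up the class of metrics in which we work.
The framework is standard; see \cite{EW}, \cite{Bu} and \cite{DHW}.

Write $n=m+l+1$ with $m\ge1$ and $l\ge0$, and set $p=4m$, $q=4l$.
The group $\Sp(m+1)\times\Sp(l+1)$ acts on $\HP^n$ with singular orbits $\HP^l$ and $\HP^m$.
Their complement is the product of an open interval with
\[
Q=(S^{p+3}\times S^{q+3})/\Sp(1),
\]
which is an $S^3$-bundle over $\HP^m\times\HP^l$.
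For $(X,Y)\in S^{p+3}\times S^{q+3}$, let $\omega_1=X^*dX$ and $\omega_2=Y^*dY$ be the Hopf connection forms.
The tensor $g_0=|\omega_1-\omega_2|^2$ descends to $Q$ and restricts to the unit round metric on each fiber.
Let $g_1$ and $g_2$ be the metrics on $\HP^m$ and $\HP^l$ induced by the unit spheres.
We consider
\begin{equation}\label{ansatz}
g=dt^2+A(t)g_0+B(t)g_1+C(t)g_2,\qquad f=f(t),
\end{equation}
and write $A=a^2$, $B=b^2$, $C=c^2$.
When $l=0$, every term and equation involving $C$ is omitted.

The three summands of $TQ$ are irreducible and inequivalent under the isotropy group.
By the formulas for Riemannian submersions with totally geodesic fibers \cite[Chapter 9]{Be}, the Ricci eigenvalues of an orbit are
\[
r_a=\frac2A+\frac{pA}{B^2}+\frac{qA}{C^2},\qquad
r_b=\frac{p+8}{B}-\frac{6A}{B^2},\qquad
r_c=\frac{q+8}{C}-\frac{6A}{C^2}.
\]
Its scalar curvature is
\begin{equation}\label{scal}
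R=\frac6A+\frac{p(p+8)}B-\frac{3pA}{B^2}+\frac{q(q+8)}C-\frac{3qA}{C^2}.
\end{equation}
With primes denoting $t$-derivatives, put $L_a=a'/a$, $L_b=b'/b$, $L_c=c'/c$, and
\[
|L|^2=3L_a^2+pL_b^2+qL_c^2,\qquad \xi=3L_a+pL_b+qL_c-f',\qquad \cL v=v''+\xi v'.
\]
We study the system
\begin{equation}\label{sys}
\cL\log a=r_a-1,\qquad \cL\log b=r_b-1,\qquad \cL\log c=r_c-1,\qquad \cL f=-2f,
\end{equation}
which is invariant under translation and reversal of $t$.

\begin{lemma}\label{Bianchi}
Suppose that \eqref{sys} holds on $(0,T)$ and that $g$ and $f$ extend smoothly across a singular orbit at $t=0$.
Then \eqref{sol} holds, and
\begin{equation}\label{constr}
\xi'=-1-|L|^2,\qquad \xi^2-|L|^2-R+4n-2=2f.
\end{equation}
\end{lemma}

\begin{proof}
The first three equations in \eqref{sys} are the components of \eqref{sol} tangent to $Q$.
The mixed components vanish by symmetry.
The $dt^2$ component of $g-\Ric-\nabla^2f$ is $D=\xi'+1+|L|^2$, and \eqref{sys} gives
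\[
D=R-(4n-2)-\xi^2+|L|^2+2f.
\]
Since $R'=-2(3r_aL_a+pr_bL_b+qr_cL_c)$, differentiation yields $D'=-2\xi D$.
Thus $(e^{-f}a^3b^pc^q)^2D$ is constant.
As $t\to0$, $D$ is bounded and $a\to0$, so $D\equiv0$.
\end{proof}

Near $\HP^l$, both $A$ and $B$ tend to zero, and it is better to replace $A$ by a quantity that does not.
Define
\[
\beta=b'^2,\qquad z=\frac AB,\qquad H=4\beta+16-12z,\qquad \frac1Z=\frac1A-\frac1B,
\]
the last wherever $A<B$. Then $z=Z/(Z+B)$ and
\begin{equation}\label{La}
L_a=zL_b+(1-z)\frac{Z'}{2Z}.
\end{equation}

\begin{lemma}\label{squares}
The first three equations in \eqref{sys} are equivalent to
\begin{align}
\cL A+2(A-2)&=4a'^2+\frac{2pA^2}{B^2}+\frac{2qA^2}{C^2},\label{Aeq}\\
\cL B+2(B-p)&=H,\label{Beq}\\
\cL C+2(C-q)&=4c'^2+16-\frac{12A}{C}.\label{Ceq}
\end{align}
Where $A<B$, equation \eqref{Aeq} may be replaced by
\begin{equation}\label{Zeq}
\cL Z+2(Z-2)=8z-4zZ\,\frac{1-\beta}B+(1+z)\frac{Z'^2}Z-4zL_bZ'+\frac{2qZ^2}{C^2}.
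\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $\cL e^{v}=e^v(\cL v+v'^2)$.
For $u=1/A-1/B$, the same identity gives
\[
\cL u=2u-\frac4{A^2}+\frac{16}{B^2}-\frac{12A}{B^3}-\frac{2q}{C^2}+\frac{4L_a^2}A-\frac{4L_b^2}B.
\]
Substituting $L_a=zL_b-Au'/2$ and $Au=1-z$, we obtain
\[
\cL u=2u-4(1+2z)u^2+4zu\,\frac{1-\beta}B-4zL_bu'+Au'^2-\frac{2q}{C^2}.
\]
Now use $\cL Z=-Z^2\cL u+2Z'^2/Z$. Given \eqref{Beq}, these steps are reversible.
\end{proof}

The next lemma is a case of the singular initial value problem treated in \cite{EW} and \cite{Bu}.
We include a proof in order to identify the free parameters.

\begin{lemma}\label{local}
System \eqref{sys} has the following solutions for small $t>0$.
\begin{enumerate}
\item[(I)] For $Z_0,C_0>0$ and $f_0\in\mathbb R$, a solution that extends smoothly across $\HP^l$, with $b(0)=0$, $b'(0)=1$ and $(Z,C,f)(0)=(Z_0,C_0,f_0)$. If $f_0=0$, then $f\equiv0$.
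\item[(II)] For $l=0$, $B_0>0$ and $f_0\in\mathbb R$, a solution that extends smoothly across $\HP^m$, with $a(0)=0$, $a'(0)=1$ and $(B,f)(0)=(B_0,f_0)$.
\end{enumerate}
In both cases $A,B,C,Z,f$ are smooth functions of $t^2$, and the solution depends continuously on the parameters.
\end{lemma}

\begin{proof}
Let $\partial=t\,d/dt$ and $\zeta=t^2$, so that $t^2\cL=\partial^2+(t\xi-1)\partial$.
For (I), use the unknowns $f$, $\log c$, $\gamma=\log(b/t)$ and $Z$.
We have $z=Z/(Z+\zeta e^{2\gamma})$ and $t^2(1-\beta)/B=e^{-2\gamma}-(1+\partial\gamma)^2$.
By \eqref{La}, the equations multiplied by $t^2$, together with $\partial\zeta=2\zeta$, form a smooth autonomous system for $\zeta$, the unknowns and their $\partial$-derivatives.
It has a rest point wherever $\zeta$, $\gamma$ and all the derivatives vanish.
The linearization there is block triangular.
The eigenvalue $2$ comes from $\zeta$, and the remaining ones are
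\[
0,\ -(p+2)\ \text{ for each of } f,\ \log c;\qquad -1,\ -(2p+4)\ \text{ for }\gamma;\qquad 0,\ -(p+6)\ \text{ for }Z.
\]
A rest point with exactly one eigenvalue of positive real part has a unique smooth strong unstable curve, which varies continuously with parameters \cite{HPS}.
Here this curve is a graph over the $\zeta$-axis, and it is the required solution.
If $f_0=0$, uniqueness places it in the invariant set $f=\partial f=0$.
For (II), use $f$, $\log b$ and $\log(a/t)$.
The corresponding eigenvalues are $0,-2$ twice and $-1,-4$, and the argument is the same.

For smoothness in (I), put $P=tX\in\mathbb H^{m+1}$ and $DP=dP-P\omega_2$. Then
\[
g=\frac B{t^2}|DP|^2+\frac{t^2-B}{t^4}\,(t\,dt)^2-\frac{B-A}{t^4}\,|\mathrm{Im}\,P^*DP|^2+Cg_2.
\]
Since $B-A=B^2/(Z+B)$, all the coefficients are smooth in $t^2=|P|^2$.
In (II), put $P=tY\in\mathbb H$ and $DP=dP-P\omega_1$. Then $g=t^{-2}A|DP|^2+t^{-4}(t^2-A)(t\,dt)^2+Bg_1$, which is smooth as well.
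\end{proof}

\section{Preliminaries}\label{PR}

We now let the dimension grow. Set $\eps=1/p$ and $x=B/p$.
Two cases will be treated together:
\[
\begin{array}{llllll}
\text{(S)} & l=0, & \phi=2f/p, & \theta=0, & \theta_0=0, & I=[-\tfrac32,-\tfrac43];\\[4pt]
\text{(E)} & f\equiv0, & \phi=(q-C)/p, & \theta=p/q, & \theta_0=1, & I=[-\tfrac14,\tfrac14].
\end{array}
\]
Throughout, $\eps+|\theta-\theta_0|$ is assumed to be sufficiently small, and $o(1)$ refers to the limit in which it tends to zero.
All estimates are uniform in the parameters $\mu$ and $\eta$ introduced below.
Where $b'\ne0$ we use $x$ as the independent variable, and denote $x$-derivatives by dots.
Define
\[
\cM v=4\eps x\beta\,\ddot v+2(1-x)\dot v+2v,\qquad G=\frac{\dot\phi}{1-\theta\phi}.
\]
The following lemma plays the role of the chain rule computation in \cite{D}.

\begin{lemma}\label{chain}
For a solution of \eqref{sys} with $b'\neq0$, we have $\cL v+2v=\cM v+\eps H\dot v$ for every $v$. Moreover,
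\begin{gather}
\cM(A-2)=\eps K,\qquad K=\frac{4x\beta\dot A^2}A+\frac{2A^2}{x^2}+\frac{2\theta A^2}{(1-\theta\phi)^2}-H\dot A,\label{Ax}\\
\cM\phi=-\eps(H\dot\phi+J),\label{phix}\\
\eps x\dot\beta+\beta\Big(1-xG-\eps+3\eps x\frac{\dot A}A\Big)=1-x+\eps(8-6z).\label{betax}
\end{gather}
Here $J=0$ in case (S). In case (E),
\begin{equation}\label{cprime}
J=4c'^2+16-\frac{12A}C,\qquad c'^2=\frac{\theta x\beta\dot\phi^2}{1-\theta\phi}.
\end{equation}
\end{lemma}

\begin{proof}
From $px=b^2$ we obtain
\begin{equation}\label{rules}
x'^2=4\eps x\beta,\qquad L_bv'=2\eps\beta\dot v,\qquad bb''=x\dot\beta.
\end{equation}
By \eqref{Beq}, $\cL x=2(1-x)+\eps H$. The first claim follows, since $\cL v=x'^2\ddot v+(\cL x)\dot v$.
Applying it to \eqref{Aeq}, and to $\cL f=-2f$ or \eqref{Ceq}, gives \eqref{Ax}, \eqref{phix} and \eqref{cprime}. Note that $C=q(1-\theta\phi)$ in case (E).
Finally, the second equation in \eqref{sys} reads
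\begin{equation}\label{bsecond}
bb''-\beta+\xi bb'=p+8-6z-B,
\end{equation}
and $\xi bb'=\beta(p-pxG+3x\dot A/A)$. Division by $p$ gives \eqref{betax}.
\end{proof}

When $\eps=0$, these equations are solved by
\[
A_\eta=2+2\eta(x-1),\qquad \phi_\mu=\mu(x-1),\qquad
\beta_\mu=\frac{(1-x)y}{y-\mu x},\quad\text{where } y=1+\theta_0\mu(1-x).
\]
This is the parabolic limit.
If $|x-1|=e^{2\tau}$, then $A_\tau=2A-4$, $B_\tau=2B-2p$ and $C_\tau=2C-2q$.
To leading order, this is the rescaled Ricci flow $g_\tau=2g-2\Ric$ on $S^3\times\HP^m\times\HP^l$.
The regions $x<1$ and $x>1$ are two ancient solutions that leave the product Einstein metric in opposite directions.

The plan is to start a solution at each singular orbit and follow it along one of these flows to the turning point $x=1$.
Joining the two values of $\beta$ in a $C^1$ fashion forces $\mu\to1$.
The slope $\eta$ is left free by the limit. It is fixed by a term of order $\eps^{3/2}$ in the jump of $A$, which we compute in Proposition \ref{balance}.

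We fix two constants. Observe that $\beta_1=1-\theta_0x/(1+\theta_0)$ and
\[
\frac{\partial\beta_\mu}{\partial\mu}\Big|_{\mu=1}=\frac{x}{(1+\theta_0)^2(1-x)}.
\]
The function $|x/(1-x)|$ is at most $11$ when $|x-1|=\frac1{10}$, and at least $19$ when $|x-1|=\frac1{20}$.
We can therefore fix a small $\delta>0$, and put $\rho=15\delta/(1+\theta_0)^2\le\frac1{20}$, so that the following hold.
\begin{enumerate}
\item[(a)] If $|\mu-1|\le2\delta$, $x\in[0,\frac74]$ and $|x-1|\ge\frac1{25}$, then $y\ge\frac15$ and $\frac1{20}\le\beta_\mu\le5$.
In particular, $1-\mu x/y=(1-x)/\beta_\mu$ has the sign of $1-x$ and is bounded away from zero.
\item[(b)] If $|\mu-1|\le\delta$ and $\frac1{20}\le|x-1|\le\frac1{10}$, then $\beta_\mu-\beta_1$ has the sign of $(\mu-1)(1-x)$, and $|\beta_\mu-\beta_1|\ge|\mu-1|$.
\item[(c)] If $|\mu-1|\le\delta$, then $|\beta_\mu-\beta_1|<\rho$ at $|x-1|=\frac1{10}$. If $|\mu-1|=\delta$, then $|\beta_\mu-\beta_1|>\rho$ at $|x-1|=\frac1{20}$.
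\end{enumerate}

We always travel towards $x=1$, and $\sigma$ denotes the distance covered in the variable $x$.
Two elementary facts about linear equations will be used repeatedly.

\begin{lemma}\label{relax}
Let $u$ be continuous on $[0,\sigma_1]$ and satisfy $\lambda u_\sigma=h-u$ on $(0,\sigma_1]$, where $\lambda>0$ and $h$ are continuous and $h$ is bounded.
Then $u(\sigma)$ is a weighted average of $u(0)$ and the values of $h$ on $(0,\sigma]$, in which $[0,r]$ has total weight $E(r)=\exp(-\int_r^\sigma\lambda^{-1})$.
In particular, $u(0)$ has no weight if $\lambda^{-1}$ is not integrable at $0$, and $[0,\sigma-\sqrt\eps]$ has weight $o(1)$ if $\lambda=O(\eps)$.

If $\cM v=k$, then for $x\neq1$ this applies to $V=v+(1-x)\dot v$, with $h=k/2$ and $\lambda=2\eps x\beta/|1-x|$. Furthermore,
\begin{equation}\label{slope}
\frac d{dx}\Big(\frac v{x-1}\Big)=-\frac V{(x-1)^2},\qquad \dot v=\frac{v-V}{x-1}.
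\end{equation}
\end{lemma}

\begin{proof}
Variation of constants gives $u(\sigma)=E(0)u(0)+\int_0^\sigma h\,dE$.
For the second part, $\dot V=(1-x)\ddot v$ and $4\eps x\beta\ddot v=k-2V$.
The identities \eqref{slope} restate the definition of $V$.
\end{proof}

\begin{lemma}\label{laplace}
Suppose that $|x_1-1|\le\frac1{10}$, that $\frac13\le\beta\le2$, and that
\[
\dot u+\frac{1-x}{2\eps x\beta}\,u=h
\]
on an interval that starts at $x_1$ and lies between $x_1$ and $1$. Then, for an absolute $\kappa>0$,
\[
|u(x)|\le|u(x_1)|\,e^{-\kappa(x-x_1)^2/\eps}+O(\sqrt\eps)\sup|h|.
\]
Suppose in addition that $x_1\ne1$ is fixed, that the interval reaches $1$, that $u(x_1)=O(1)$, and that $h$ and $\beta$ are within $o(1)$ of functions $h_0$ and $\beta_0$ that are bounded in $C^1$. Then
\[
u(1)=\operatorname{sgn}(1-x_1)\sqrt{\pi\eps\beta_0(1)}\,\big(h_0(1)+o(1)\big).
\]
\end{lemma}

\begin{proof}
The kernel in the variation of constants formula is $\exp\big(-\int_r^x\frac{1-w}{2\eps w\beta(w)}\,dw\big)$, which is at most $e^{-\kappa(x-r)^2/\eps}$.
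This gives the first claim.
For $x=1$ and $|r-1|=\sqrt\eps\,w$, the kernel equals $e^{-w^2/(4\beta_0(1))}+o(1)$, locally uniformly in $w$.
The second claim follows by dominated convergence.
\end{proof}

\section{The Singular Orbits}\label{SO}

In this section, we show that the solutions from Lemma \ref{local} follow the parabolic limit, in the sense that
\begin{equation}\label{outer}
\|A-A_\eta\|_{C^1}+\|\phi-\phi_\mu\|_{C^1}+\|\beta-\beta_\mu\|_{C^0}=o(1)
\end{equation}
on suitable intervals of $x$.
In the two continuity arguments below, $B''(0)\ne0$.
Hence the unknowns are smooth functions of $x$ up to the singular orbit, where $x\beta$ vanishes.
It follows that the initial value of $V$ has no weight in Lemma \ref{relax}.

\begin{prop}\label{left}
Let $|\mu-1|\le2\delta$ and $-\frac32\le\eta\le\frac12$.
The solution of type (I) with $\phi(0)=-\mu$ and $Z(0)=2-2\eta$ exists, with $b'>0$, until $x=\frac{24}{25}$.
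It satisfies \eqref{outer} on $[\frac12,\frac{24}{25}]$.
\end{prop}

\begin{proof}
By \eqref{La}, $x\dot A/A=z+(1-z)x\dot Z/Z$. So \eqref{betax} may be written as
\begin{equation}\label{betapole}
\eps x\dot\beta+\big(1+\eps(3z-1)\big)(\beta-1)=x(\beta G-1)+\eps(1-z)\Big(9-3x\beta\frac{\dot Z}Z\Big).
\end{equation}
By Lemma \ref{chain} and \eqref{rules}, equation \eqref{Zeq} becomes
\begin{equation}\label{Zx}
\cM(Z-2)=8z+\eps\Big[4zZ\frac{\beta-1}x+\frac{4(1+z)x\beta\dot Z^2}Z-(8z\beta+H)\dot Z+\frac{2\theta Z^2}{(1-\theta\phi)^2}\Big].
\end{equation}
At $x=0$ we have $\beta=z=1$.
Equations \eqref{phix}, \eqref{betapole} and \eqref{Zx} then give, in turn, $\dot\phi(0)=\mu+O(\eps)$, $\dot\beta(0)=O(1)$ and $\dot Z(0)=6-Z(0)+O(\eps)$.
Thus the bounds
\begin{equation}\label{boot1}
\tfrac1{30}\le\beta\le10,\qquad \tfrac12\le Z\le6,\qquad |\dot Z|\le200,\qquad |\dot\phi-\mu|\le\tfrac1{10}
\end{equation}
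hold strictly at $x=0$.
We show that they improve on any interval $[0,x_1]\subset[0,\frac{24}{25}]$ on which they hold.

On such an interval $0<z\le1$ and $1-\theta\phi\ge\frac45$, so $\cM\phi=O(\eps)$.
Lemma \ref{relax} gives $\phi=\phi_\mu+O(\eps)$ in $C^1$.

Since $x\dot A/A$ is bounded, the coefficient of $\beta$ in \eqref{betax} is $1-\mu x/y+o(1)$.
By (a), Lemma \ref{relax} applies to $\beta$ with $\lambda=O(\eps x)$ and $h=\beta_\mu+o(1)$.
Hence $\beta=\beta_\mu+o(1)$.
Also $\eps(1-z)=x/(Z+B)\le2x$, so the right side of \eqref{betapole} is $O(x)$.
Lemma \ref{relax}, applied to $\beta-1$, gives $\beta-1=O(x)$.

Consequently \eqref{Zx} reads $\cM(Z-2)=8z+O(\eps)$, where $z\le\min\{1,6\eps/x\}$.
The function $V$ associated to $Z-2$ therefore satisfies $|V|\le5$, and $V=o(1)$ locally uniformly in $x>0$.
By \eqref{slope}, $Z=A_\eta+o(1)$ and $|\dot Z|\le128+o(1)$, while $\dot Z=2\eta+o(1)$ for $x\ge\frac12$.

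As $1\le A_\eta\le5$ on $[0,1]$, all the inequalities in \eqref{boot1} are strict.
Away from $x=0$, they keep the solution in a compact part of the phase space and bound $x'$ from below.
So the solution reaches $x=\frac{24}{25}$.
Finally, $A=ZB/(Z+B)=Z+O(\eps)$ in $C^1$ for $x\ge\frac12$.
\end{proof}

At the other singular orbit, the two cases differ.
In case (S), the limiting flow ends when the three-sphere shrinks to a point.

\begin{prop}\label{right}
Let $|\mu-1|\le\delta$ and $\eta\in I$.
There is a solution of \eqref{sys}, depending continuously on $(\mu,\eta)$, that extends smoothly across $\HP^m$ and along which $x$ decreases to $\frac{21}{20}$ with $b'<0$.
It satisfies \eqref{outer} on $[\frac{21}{20},\frac{11}{10}]$.
\end{prop}

\begin{proof}
In case (E), exchange $(p,B)$ with $(q,C)$ and apply Proposition \ref{left} with the parameters $(1/\mu,-\eta/\mu)$.
The independent variable is now $\tilde x=C/q=1-\theta\phi$, and $\theta(1-x)=(\tilde x-1)/\mu+o(1)$ in $C^1$.
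Thus $x$ decreases past $\frac{21}{20}$, and $\tilde x=y+o(1)$ in $C^1$.
The statements about $A$ and $\phi$ follow.
We also have
\[
c'^2=\beta_{1/\mu}(y)+o(1)=\frac{\mu^2x(1-x)}{y-\mu x}+o(1),
\]
and \eqref{cprime} gives $\beta=\beta_\mu+o(1)$.

In case (S), let $x_0=1-1/\eta\in[\frac53,\frac74]$ be the zero of $A_\eta$.
Take the solution of type (II) with initial values $x=x_0$ and $\phi=\mu(x_0-1)$.
By \eqref{Beq}, $4B''(0)=2p(1-x_0)+16<0$.
Hence $\dot A(x_0)=4\eta+O(\eps)$, and \eqref{phix} gives $\dot\phi(x_0)=\mu+O(\eps)$.
Consider an interval $[x_1,x_0)$, with $x_1\ge\frac{21}{20}$, on which
\begin{equation}\label{boot2}
0<\beta\le10,\qquad A\le3,\qquad -200\le\dot A\le0,\qquad a'\le2,\qquad |\dot\phi-\mu|\le\tfrac1{10}.
\end{equation}
Note that $a'\ge0$ there. As before, $\phi=\phi_\mu+O(\eps)$ in $C^1$.

By \eqref{Ax}, $\cM(A-2)=4a'^2+O(\eps)$, so the associated $V$ satisfies $-O(\eps)\le V\le9$.
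By \eqref{slope},
\[
\frac{A-2}{x-1}=2\eta+\int_x^{x_0}\frac{V(r)}{(r-1)^2}\,dr,\qquad \dot A=\frac{A-2}{x-1}-\frac V{x-1}.
\]
For $x_0-x\le\frac1{30}$ the integral is at most $1$, and so $\dot A\le-1$.
Since $A$ is monotone, $A\ge\min\{x_0-x,\frac1{30}\}$ on the whole interval.
Therefore $a'^2=\eps x\beta\dot A^2/A$, and with it $V$, is $o(1)$ locally uniformly in $x<x_0$.
The integral is then $o(1)$.
We conclude that $A=A_\eta+o(1)$ and $-190\le\dot A\le-2$, and that $\dot A=2\eta+o(1)$ locally uniformly in $x<x_0$.

Next, \eqref{betax} reads
\[
\eps x\beta_\sigma=x-1+O(\eps)-\Gamma\beta,\qquad \Gamma=\mu x-1+O(\eps)+3\eps x|\dot A|/A.
\]
Thus Lemma \ref{relax} applies with initial value $0$, with $\lambda=O(\eps)$, and with $0<h\le\beta_\mu+o(1)$.
Moreover, $h=\beta_\mu+o(1)$ locally uniformly in $x<x_0$.
It follows that $\beta\le6$, that $\beta$ cannot return to zero, and that $\beta=\beta_\mu+o(1)$ locally uniformly in $x<x_0$.

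Finally, $pL_b-f'=px'(1-xG)/(2x)\ge0$. The first equation in \eqref{sys} gives
\[
aa''=2-2a'^2-(pL_b-f')aa'+pz^2-A\le2-2a'^2+O(\eps).
\]
Since $a'(0)=1$, we obtain $a'\le\frac32$.
All of \eqref{boot2} has been improved, so the solution continues to $x=\frac{21}{20}$.
\end{proof}

\section{The Turning Point}\label{TP}

At $x=1$ the coefficient of $\dot v$ in $\cM$ vanishes, and the second derivative can no longer be neglected.
Here we examine what happens nearby.

For $|\mu-1|\le\delta$ and $\eta\in I$, call the solutions from Propositions \ref{left} and \ref{right} the left and right halves.
Set
\[
s=\beta-1+\nu x,\qquad \nu=\frac\theta{1+\theta}.
\]
By (c) and \eqref{outer}, each half arrives at $|x-1|=\frac1{10}$ with $|s|<\rho$.
We continue it from there until $x=1$ or $|s|=\rho$, whichever happens first, and call this its stopping point.
On this last stretch, $\frac13\le\beta\le2$.

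\begin{lemma}\label{inner}
Each half exists up to its stopping point.
On the last stretch, $A=A_\eta+o(1)$ and $\phi=\phi_\mu+o(1)$ in $C^1$, and $\ddot A=O(1)$ where $|x-1|\le\frac1{20}$.
If the half reaches $x=1$, then $A(1)=2+O(\eps)$ and $\phi(1)=O(\eps)$.
\end{lemma}

\begin{proof}
Let $v$ be $A-2$ or $\phi$.
As long as $|\dot A-2\eta|\le1$ and $|\dot\phi-\mu|\le1$, we have $1\le A\le3$ and $|\phi|\le\frac14$, so $\cM v=k=O(\eps)$.
Measure $\sigma$ from $|x-1|=\frac1{10}$, where $V=o(1)$ by \eqref{outer}.
Lemma \ref{relax} gives $|V|\le O(\eps)+o(1)e^{-\kappa\sigma/\eps}$ for an absolute $\kappa>0$.
By \eqref{slope}, $\dot v$ changes by $o(1)$ while $|x-1|\ge\sqrt\eps$.
Where $|x-1|\le\frac1{20}$, we have $V=O(\eps)$ and $\ddot v=(k-2V)/(4\eps x\beta)=O(1)$.
So $\dot v$ changes by $O(\sqrt\eps)$ on the remaining interval, and the assumed bounds persist.
Lastly, $v(1)=V(1)$.
\end{proof}

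The function $s$ is controlled by a Bochner formula whose zero-order term has a favorable sign.

\begin{lemma}\label{bochner}
On the last stretch,
\begin{equation}\label{seq}
4\eps x\beta\,\ddot s+2(1-x)\dot s=\Lambda s+O\big(\eps(1+\dot s^2)\big),\qquad 1\le\Lambda\le3.
\end{equation}
If $|s|=\rho$ at the stopping point, then $s\,s_\sigma>0$ there.
The stopping point, and the solution at that point, depend continuously on $(\mu,\eta)$.
\end{lemma}

\begin{proof}
We have $\cL b=(p+8-6z+\beta)/b-b$. By \eqref{constr} and \eqref{rules},
\[
\cL\beta=2b''^2+2b'(\cL b)'+2\beta(1+|L|^2)=2\beta\Big(|L|^2-\frac1x\Big)+O\big(\eps(1+\dot\beta^2)\big).
\]
By Lemma \ref{inner} and \eqref{cprime}, $|L|^2=\beta/x+\theta x\beta G^2+O(\eps)$.
By \eqref{betax}, $x\beta G=\beta-1+x+O(\eps(1+|\dot\beta|))$.
Up to an error $O(\eps(1+\dot\beta^2))$, then, $\cL\beta$ equals
\[
\frac2x\Big[\beta(\beta-1)+\theta(\beta-1+x)^2\Big]=\frac2x\Big[s+(1+\theta)s^2\Big]-2\nu(1-x).
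\]
Adding $\cL(\nu x)=2\nu(1-x)+O(\eps)$ gives \eqref{seq}, with $\Lambda=2(1+(1+\theta)s)/x$.

Suppose that $s=\rho$ and $\dot s=0$ at the stopping point.
Then $\ddot s>0$ by \eqref{seq}, so $s>\rho$ slightly earlier, which is impossible.
The case $s=-\rho$ is the same.
Thus both stopping conditions are met transversally, and continuity follows.
\end{proof}

Let the left and right halves have parameters $(\mu_-,\eta_-)$ and $(\mu_+,\eta_+)$.
Subscripts $-$ and $+$ on other quantities denote their values at the respective stopping points.
On the box $\mathcal B=([1-\delta,1+\delta]\times I)^2$, define the continuous map
\[
F=(F_1,F_2,F_3,F_4)=\big(s_--s_+,\ (s_\sigma)_-+(s_\sigma)_+,\ \dot A_--\dot A_+,\ A_--A_+\big).
\]
Lemma \ref{inner} gives
\begin{equation}\label{F3}
F_3=2(\eta_--\eta_+)+o(1)\quad\text{on }\mathcal B.
\end{equation}
The main computation of the article is the following.

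\begin{prop}\label{balance}
If $F_1=F_2=0$, then $|s_\pm|<\rho$ and both halves reach $x=1$.
If also $F_3=0$, then
\[
F_4=-\eps^{3/2}\sqrt{\pi\beta_1(1)}\,\big(\Phi(\eta_-)+o(1)\big),\qquad
\Phi(\eta)=\begin{cases}8(1-\eta)(\eta^2-2)&\text{in case (S)},\\ 4\eta(9-\eta^2)&\text{in case (E)}.\end{cases}
\]
\end{prop}

\begin{proof}
If $s_-=s_+=\pm\rho$, then the two terms of $F_2$ have the same strict sign by Lemma \ref{bochner}.
This proves the first claim.
The two halves therefore define a $C^1$ function $s$ on $[\frac9{10},\frac{11}{10}]$, which is smooth up to $x=1$ from each side.

We first show that $s$ is much smaller than $\rho$. Let
\[
\psi(x)=\frac{\cosh(\eps^{-1/4}(x-1))}{\cosh(\eps^{-1/4}/10)}.
\]
Then $s<\psi$ at the endpoints.
At a positive maximum of $s-\psi$, we have $\dot s=\dot\psi$ and $\ddot s\le\ddot\psi$, with one-sided second derivatives if the point is $x=1$.
Since $(1-x)\dot\psi\le0$, $\ddot\psi=\eps^{-1/2}\psi$ and $\dot\psi^2\le\eps^{-1/2}\psi$, equation \eqref{seq} gives $s\le O(\sqrt\eps)\psi+O(\eps)$ at that point.
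Hence $s\le\psi+O(\eps)$ everywhere, and the same holds for $-s$.
In particular, $s=O(\eps)$ for $|x-1|\le\frac1{20}$.
By (b) and \eqref{outer}, it follows that $\mu_\pm=1+o(1)$.

On each side of $1$, the mean value theorem gives a point with $\frac1{25}\le|x-1|\le\frac1{20}$ at which $\dot s=O(\eps)$.
From that point on, and as long as $|\dot s|\le1$, equation \eqref{seq} shows that $u=\dot s$ satisfies the equation of Lemma \ref{laplace} with $h=O(1)$.
Thus $\dot s=O(\sqrt\eps)$ all the way to $x=1$, and
\begin{equation}\label{betaC1}
\beta=\beta_1+o(1)\quad\text{in } C^1\big([\tfrac{24}{25},\tfrac{26}{25}]\big).
\end{equation}

Now work on one half, in this interval, and put $W=4x\beta\ddot A$. By \eqref{Ax},
\begin{equation}\label{Wdef}
W=K-\frac2\eps\big(A-2+(1-x)\dot A\big),\qquad\text{so that}\qquad \dot W+\frac{1-x}{2\eps x\beta}\,W=\dot K.
\end{equation}
Since $z=\eps A/x$, the quantity $K$ is a smooth function of $(x,A,\dot A,\beta,\phi,\eps,\theta)$.
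By Lemma \ref{inner}, \eqref{betaC1} and $\mu_\pm=1+o(1)$, the chain rule gives
\[
\dot K=\dot K_\eta+O(|W|)+o(1),
\]
where $\eta$ is the parameter of the half and
\[
K_\eta(x)=\frac{16\eta^2x\beta_1}{A_\eta}+\frac{2A_\eta^2}{x^2}+\frac{2\theta_0A_\eta^2}{(2-x)^2}-2\eta(4\beta_1+16).
\]
We know that $W=O(1)$, so $\dot K=O(1)$.
The first part of Lemma \ref{laplace} then gives $W=O(\sqrt\eps)$ for $|x-1|\le\frac1{50}$.
There $\dot K=\dot K_\eta+o(1)$, and the second part gives
\begin{equation}\label{Wpm}
W_\mp=\pm\sqrt{\pi\eps\beta_1(1)}\,\big(\dot K_{\eta_\mp}(1)+o(1)\big).
\end{equation}
In case (S), $\beta_1=1$ and
\[
\dot K_\eta(1)=8\eta^2(1-\eta)+16(\eta-1)=\Phi(\eta).
\]
In case (E), $\beta_1=1-x/2$ and
\[
\dot K_\eta(1)=-4\eta^3+16(\eta-1)+16(\eta+1)+4\eta=\Phi(\eta).
\]

Finally, suppose that $F_3=0$, so that $\eta_+=\eta_-+o(1)$ by \eqref{F3}.
At $x=1$, the two halves have the same $\beta$ and $\dot A$, while their values of $A$ and $\phi$ differ by $O(\eps)$.
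Hence $K_--K_+=O(\eps)$.
By \eqref{Wdef}, $2F_4/\eps=O(\eps)-(W_--W_+)$, and \eqref{Wpm} completes the proof.
\end{proof}

\begin{rem}
In case (S), the root $\eta=1$ of $\Phi$ belongs to a known singular solution.
It is the Ricci-flat cone over Jensen's Einstein metric on $S^{p+3}$ \cite{J}, on which $A/B=2/(p+6)$, with a Gaussian potential.
The root that we use is $\eta=-\sqrt2$.
\end{rem}

\section{Matching}\label{MA}

We now join the two halves by a degree argument.
In each case, $\Phi$ has exactly one zero $\eta_*$ in $I$, namely $-\sqrt2$ in case (S) and $0$ in case (E).
This zero is simple and lies in the interior of $I$.

\begin{prop}\label{exist}
In each of the cases (S) and (E), if $\eps+|\theta-\theta_0|$ is sufficiently small, then some left half and some right half join at $x=1$ to give a smooth solution of \eqref{sol} on $\HP^n$.
\end{prop}

\begin{proof}
By (b), (c) and \eqref{outer},
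\begin{equation}\label{faces}
s_-=\pm\rho\ \text{ if }\mu_-=1\pm\delta,\qquad s_+=\mp\rho\ \text{ if }\mu_+=1\pm\delta.
\end{equation}
So, by Proposition \ref{balance}, $|\mu_\pm-1|<\delta$ wherever $F_1=F_2=0$.
We deform $F$ by three successive linear homotopies, and check that none of them vanishes on $\partial\mathcal B$.

First, replace $F_4$ by $-\Phi(\eta_-)$.
At a boundary zero, $F_1=F_2=F_3=0$, so one of $\eta_\pm$ is an endpoint of $I$.
By \eqref{F3}, $\eta_-$ is within $o(1)$ of that endpoint.
Then $F_4$ and $-\Phi(\eta_-)$ have the same strict sign by Proposition \ref{balance}, a contradiction.

Second, replace $F_3$ by $\eta_--\eta_+$.
At a zero, $\eta_-=\eta_*$, and $\eta_+=\eta_*+o(1)$ by \eqref{F3}.
Since also $F_1=F_2=0$, the zero is interior.

Third, replace $F_2$ by $s_-+s_+$.
At a boundary zero, $\eta_\pm=\eta_*$, so \eqref{faces} and $F_1=0$ give $s_-=s_+=\pm\rho$.
Then $F_2$ and $s_-+s_+$ have the same strict sign by Lemma \ref{bochner}, again a contradiction.

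After an invertible linear change in the target, we have reached the map $(s_-,s_+,\eta_--\eta_+,\Phi(\eta_-))$.
By \eqref{faces}, it is homotopic without boundary zeros to $(\mu_--1,\,1-\mu_+,\,\eta_--\eta_+,\,\Phi(\eta_-))$.
This map has a single zero, which is non-degenerate.
Therefore $F$ has degree $\pm1$, and it vanishes somewhere in $\mathcal B$.

Take the two halves given by a zero of $F$, and reverse $t$ on the right half.
At $x=1$, they have the same values of $B$, $\beta$, $\dot\beta$, $A$ and $\dot A$.
Hence $a$, $a'$, $b$, $b'$ and $b''$ agree, and by \eqref{bsecond} so does $\xi$.
In case (S), the definition of $\xi$ shows that $f'$ agrees, and then \eqref{constr} shows that $f$ agrees.
In case (E), the definition of $\xi$ shows that $L_c$ agrees, and \eqref{constr} shows that $R$ agrees.
By \eqref{scal}, $R$ is strictly decreasing in $C$ for $C>A$. Since $C=q+O(1)$ on both sides, $C$ agrees as well.

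The halves thus have the same Cauchy data for \eqref{sys}, and form one smooth solution on an interval $(0,T)$.
It extends smoothly across $\HP^l$ at one end and across $\HP^m$ at the other, so it defines a metric and a function on $\HP^n$.
They satisfy \eqref{sol} by Lemma \ref{Bianchi}.
\end{proof}

\section{Ricci Solitons}\label{RS}

The Koiso--Cao solitons \cite{K}, \cite{C1} are built from circle bundles over complex projective spaces.
Case (S) uses the quaternionic Hopf fibration instead, and it gives our main result.

\begin{thm}\label{ThmS}
There is $n_0$ such that, for every $n\ge n_0$, the manifold $\HP^n$ carries a smooth $\Sp(n)\times\Sp(1)$-invariant shrinking gradient Ricci soliton that is not Einstein.
This soliton is neither K\"ahler nor locally a Riemannian product.
\end{thm}

\begin{proof}
Apply Proposition \ref{exist} in case (S), with $m=n-1$.
The function $f=p\phi/2$ equals $-p\mu_-/2<0$ at the point $\HP^0$, and equals $-p\mu_+/(2\eta_+)>0$ on $\HP^{n-1}$.
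If $g$ were Einstein, the trace of \eqref{sol} would make $\Delta f$ constant, and then $f$ would be constant.
So $g$ is not Einstein.

Since $H^2(\HP^n;\mathbb R)=0$, the metric is not K\"ahler.
Since $\HP^n$ is simply connected, a local product decomposition would be global by de Rham's theorem.
This is impossible, because the real cohomology ring of $\HP^n$ is generated by one element.
\end{proof}

\section{Einstein Metrics}\label{EM}

B\"ohm's metric on $\HP^2$ \cite{Bo} has a sphere as principal orbit, and so corresponds to $l=0$ in \eqref{ansatz}.
In case (E) both singular orbits are large, and we are free to vary their dimensions.

\begin{thm}\label{ThmE}
There are $c_0>0$ and $n_1$ such that, for every $n\ge n_1$, the manifold $\HP^n$ carries at least $c_0n$ pairwise non-homothetic inhomogeneous Einstein metrics of positive scalar curvature.
\end{thm}

\begin{proof}
By Proposition \ref{exist} in case (E), there is $\kappa>0$ with the following property for large $n$.
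Whenever $m+l=n-1$ and $1\le m/l\le1+\kappa$, there is a metric $g_{m,l}$ of the form \eqref{ansatz} on $\HP^n$ with $\Ric=g_{m,l}$.
The number of such pairs is at least $c_0n$.

By the Gauss equation and Lemma \ref{inner}, a plane tangent to a fiber $S^3$ at $x=1$ has sectional curvature $(1-a'^2)/A=\frac12+O(\eps)$.
The symmetric metric with $\Ric=g$ has sectional curvatures at most $1/(n+2)$, so $g_{m,l}$ is not isometric to it.
Every homogeneous Einstein metric on $\HP^n$ is homothetic to the symmetric one \cite{Z}. Hence $g_{m,l}$ is inhomogeneous.

Each orbit of the identity component of its isometry group is a connected union of orbits of $\Sp(m+1)\times\Sp(l+1)$.
If such a union contained more than one of these, it would have interior points, and the metric would be homogeneous.
So the two groups have the same orbits.
The dimensions $4m$ and $4l$ of the singular orbits are therefore homothety invariants of $g_{m,l}$, and different pairs give different metrics.
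\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} S.~Angenent and D.~Knopf, \emph{Ricci solitons, conical singularities, and nonuniqueness}, Geom. Funct. Anal. \textbf{32} (2022).

\bibitem{Be} A.~Besse, \emph{Einstein Manifolds}, Springer, 1987.

\bibitem{Bo} C.~B\"ohm, \emph{Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces}, Invent. Math. \textbf{134} (1998).

\bibitem{Bu} M.~Buzano, \emph{Initial value problem for cohomogeneity one gradient Ricci solitons}, J. Geom. Phys. \textbf{61} (2011).

\bibitem{C1} H.-D.~Cao, \emph{Existence of gradient K\"ahler--Ricci solitons}, in: Elliptic and Parabolic Methods in Geometry, A K Peters, 1996.

\bibitem{C2} H.-D.~Cao, \emph{Recent progress on Ricci solitons}, in: Recent Advances in Geometric Analysis, Adv. Lect. Math. 11, International Press, 2010.

\bibitem{Ch} H.~Chi, \emph{Positive Einstein metrics with $\mathbb S^{4m+3}$ as the principal orbit}, Compos. Math. \textbf{160} (2024).

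\bibitem{DHW} A.~Dancer, S.~Hall and M.~Wang, \emph{Cohomogeneity one shrinking Ricci solitons: an analytic and numerical study}, Asian J. Math. \textbf{17} (2013).

\bibitem{DW} A.~Dancer and M.~Wang, \emph{On Ricci solitons of cohomogeneity one}, Ann. Global Anal. Geom. \textbf{39} (2011).

\bibitem{D} B.~Davey, \emph{Parabolic theory as a high-dimensional limit of elliptic theory}, Arch. Ration. Mech. Anal. \textbf{228} (2018).

\bibitem{dDP} J.~de Dios Pont, \emph{Convex sets can have interior hot spots}, arXiv:2412.06344.

\bibitem{ES} R.~Emparan and R.~Suzuki, \emph{Topology-changing horizons at large $D$ as Ricci flows}, J. High Energy Phys. (2019), no.~7, 094.

\bibitem{EW} J.-H.~Eschenburg and M.~Wang, \emph{The initial value problem for cohomogeneity one Einstein metrics}, J. Geom. Anal. \textbf{10} (2000).

\bibitem{HPS} M.~Hirsch, C.~Pugh and M.~Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

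\bibitem{J} G.~Jensen, \emph{Einstein metrics on principal fibre bundles}, J. Differential Geom. \textbf{8} (1973).

\bibitem{K} N.~Koiso, \emph{On rotationally symmetric Hamilton's equation for K\"ahler--Einstein metrics}, in: Recent Topics in Differential and Analytic Geometry, Adv. Stud. Pure Math. 18-I, 1990.

\bibitem{P} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{WZ} X.-J.~Wang and X.~Zhu, \emph{K\"ahler--Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math. \textbf{188} (2004).

\bibitem{Z} W.~Ziller, \emph{Homogeneous Einstein metrics on spheres and projective spaces}, Math. Ann. \textbf{259} (1982).

\end{thebibliography}

\end{document}
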